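\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{lemma}{Lemma}
\newtheorem{teo}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{quest}[lemma]{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Isom}{\operatorname{Isom}}
\newcommand{\inte}{\operatorname{int}}

\title{Hyperbolic mapping tori and products in higher dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a hyperbolization theorem for mapping tori of dimension $n\geq 4$. If the fiber $F$ is atoroidal and the monodromy has infinite order in $\Out(\pi_1(F))$, the mapping torus is homotopy equivalent to a finite-volume hyperbolic manifold as soon as $F\times\R$ has any complete hyperbolic metric. We also build, in every dimension $n\geq 4$, uncountably many geometrically infinite hyperbolic manifolds diffeomorphic to $F\times\R$, with $F$ closed, that cover no manifold of finite volume. This answers a question of Italiano, Martelli, and Migliorini.
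\end{abstract}

\maketitle

\section*{Introduction}

At the end of the 1970s Thurston proved that the mapping torus of a pseudo-Anosov diffeomorphism of a surface $F$ is hyperbolic \cite{Th}. His argument takes place in the infinite cyclic cover $F\times\R$: one starts with some hyperbolic metric there, and deforms it until the monodromy becomes an isometry. In higher dimension the first fibering hyperbolic manifolds were discovered much later, by Italiano, Martelli, and Migliorini \cite{IMM} in dimension 5 and by Guo \cite{Guo} in dimension 7, see also \cite{Mar, St}. All of them come from explicit polytopes, and to our knowledge no analogue of Thurston's theorem was available. We prove one here.

Manifolds are smooth and connected. Hyperbolic metrics are complete, and may have infinite volume. Let $n\geq 4$, and let $F$ be the interior of a compact aspherical $(n-1)$-manifold $\bar F$ whose boundary components (if any) are $\pi_1$-injective and homotopy equivalent to flat manifolds. We call $F$ \emph{atoroidal} if $\pi_1(F)$ is not virtually abelian, and each of its virtually abelian subgroups of rank $\geq n-2$ preserves exactly one boundary component of the universal cover of $\bar F$. When $F$ is closed, this just means that $\pi_1(F)$ contains no $\Z^{n-2}$. A compact $n$-manifold is \emph{homotopically hyperbolic} if it is homotopy equivalent, as a pair with its boundary, to a finite-volume hyperbolic $n$-manifold with its cusps truncated.

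\begin{teo} \label{main:teo}
The mapping torus of a diffeomorphism $f$ of $\bar F$ is homotopically hyperbolic if and only if the following hold:
\begin{enumerate}
\item $F$ is atoroidal;
\item $f$ has infinite order in $\Out(\pi_1(F))$;
\item $\pi_1(F)$ is isomorphic to a discrete subgroup of $\Isom(\Hy^n)$.
\end{enumerate}
\end{teo}

For surfaces the third condition comes for free, and everything depends on the dynamics of $f$. In higher dimension the burden is entirely on the fiber. The statement is particularly simple in the closed case.

\begin{cor} \label{closed:cor}
Let $F$ be a closed manifold of dimension $\geq 3$, and suppose that $F\times\R$ has a hyperbolic metric without cusps. The mapping torus of every diffeomorphism of infinite order in $\Out(\pi_1(F))$ is homeomorphic to a closed hyperbolic manifold.
\end{cor}
\begin{proof}
The manifold $F$ is aspherical and $\pi_1(F)$ contains no $\Z^2$, so Theorem \ref{main:teo} applies. The Euler characteristic of the mapping torus vanishes, hence $n$ is odd and $n \geq 5$. We conclude with the topological rigidity theorem of Farrell and Jones \cite{FJ}.
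\end{proof}

In contrast with Thurston's proof, no deformation is needed: the monodromy is already homotopic to an isometry of the metric we start with. More precisely, we will get the following.

\begin{cor} \label{cyclic:cor}
Let $F$ be atoroidal. A hyperbolic $n$-manifold diffeomorphic to $F\times\R$ is an infinite cyclic cover of a finite-volume manifold if and only if $\Out(\pi_1(F))$ contains an element of infinite order.
\end{cor}

So being a cyclic cover depends only on the fundamental group, which is far from true when $n=3$. It remains to see whether anything else can occur. The last problem in \cite{IMM} asks if a geometrically infinite hyperbolic 5-manifold diffeomorphic to $F\times\R$ must be rigid, if it has some ending invariant, and if it may fail to cover a finite-volume manifold. One gets trivial examples by thickening a 3-manifold, so the interesting case is when $F$ is closed or has flat boundary. We construct many examples where $F$ is closed, and even hyperbolic.

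\begin{teo} \label{product:teo}
Let $F_0$ be a closed arithmetic hyperbolic manifold of simplest type of dimension $n-1\geq 3$. Let $M$ be an orientable hyperbolic 3-manifold whose fundamental group is free of finite rank $\geq 2$. There is a finite cover $F$ of $F_0$ such that $F\times\R$ has a hyperbolic metric containing $M$ as a properly embedded totally geodesic submanifold.

The metric has no cusps if $M$ has none. It belongs to a continuous family of metrics with the same properties and with pairwise non-conjugate holonomies.
\end{teo}

\begin{cor} \label{wild:cor}
Every $F_0$ as above has a finite cover $F$ such that $F\times\R$ carries uncountably many pairwise non-bilipschitz hyperbolic metrics that are geometrically infinite, have no cusps, are not rigid, and cover no hyperbolic orbifold of finite volume.
\end{cor}
\begin{proof}
The boundary of the Schottky space of rank two contains uncountably many discrete free groups without parabolics \cite{Chu}, and their limit set is the whole of $S^2$ by \cite{Mas}. We apply Theorem \ref{product:teo} to the corresponding manifolds $M$. Since $F_0$ has countably many finite covers, a single $F$ serves for uncountably many non-isometric $M$. The resulting manifolds $N_M$ have no cusps and their convex core contains $M$, so they are geometrically infinite. There are countably many lattices up to conjugacy, each with countably many finitely generated subgroups, so only countably many $N_M$ cover an orbifold of finite volume.

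Suppose that uncountably many $N_M$ are bilipschitz to one manifold $N$. Then two of the groups $\pi_1(M)$ are sent to the same subgroup of $\pi_1(N)$. Their actions on $S^2$ are thus quasiconformally conjugate, and hence conformally conjugate by Sullivan's theorem \cite{Su}, a contradiction.
\end{proof}

The proof shows that $M$, and therefore its ending lamination, is an invariant of the marked bilipschitz class of $N_M$. The idea of inserting a degenerate 3-dimensional group in a higher-dimensional Kleinian group goes back to Kapovich and Potyagailo \cite{KP} and to Bowditch and Mess \cite{BM}.

We should say what is not achieved here. Theorem \ref{main:teo} is a criterion, and we do not use it to produce new fibering manifolds. In particular we do not decide whether these exist in dimension $\geq 9$, as asked in \cite{IMM} and conjectured in \cite{Ki}; see \cite{Che} for a recent homological step in that direction. Moreover, the manifolds of Corollary \ref{wild:cor} contain half-spaces, so their limit set is not the whole sphere.

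\subsection*{Structure of the paper}
Theorem \ref{main:teo} and Corollary \ref{cyclic:cor} are proved in Section \ref{hyp:section}. The next two sections are independent of it and contain the proof of Theorem \ref{product:teo}. In Section \ref{necklace:section} we place a bent arithmetic hypersurface inside a thickening of $M$, and in Section \ref{product:section} we close this hypersurface up. Some questions are collected in Section \ref{further:section}.

\section{The hyperbolization} \label{hyp:section}

Let $F$ be atoroidal and set $K=\pi_1(F)$. The goal of this section is the following.

\begin{teo} \label{extension:teo}
Let $\alpha$ be an automorphism of $K$ of infinite order in $\Out(K)$. Every discrete faithful representation $K\to\Isom(\Hy^n)$ extends to an isomorphism from $G=K\rtimes_\alpha\Z$ onto a lattice.
\end{teo}

The plan is modelled on dimension three \cite{Th, McM}, with the double limit theorem replaced by a compactness theorem. The iterates of $\alpha$ provide a sequence of bounded cross-sections of $\Hy^n/K$. The main difficulty is that this sequence might fold back on itself, and there are no laminations to prevent that. We exclude folding by recurrence.

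\subsection{The space of representations}
Let $\calD$ be the space of discrete faithful representations $K\to\Isom(\Hy^n)$, which we suppose to be non-empty. Then $K$ is torsion-free, it has trivial centre, and its virtually solvable subgroups are finitely generated and virtually abelian. The stabilisers of the boundary components of the universal cover of $\bar F$ are the \emph{peripheral} subgroups. They are precisely the maximal virtually abelian subgroups of rank $n-2\geq 2$. So they are permuted by $\alpha$, and every $\rho\in\calD$ sends them to parabolic groups with distinct fixed points.

\begin{lemma} \label{split:lemma}
The group $K$ has no non-trivial splitting over a virtually abelian subgroup in which all the peripheral subgroups are elliptic.
\end{lemma}
\begin{proof}
Suppose that it has one, and let $C$ be the stabiliser of an edge $e$ of the Bass -- Serre tree. We map the universal cover of $\bar F$ equivariantly to the tree, transversely to the midpoint of $e$, sending each boundary component to a vertex. The preimage of the midpoint projects to a closed hypersurface $\Sigma$ in the cover $\bar F_C$ associated to $C$. Some element of $K$ has an axis through $e$. A line invariant under that element projects to a proper line in $\bar F_C$ that crosses $\Sigma$ an odd number of times. Hence the map
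$$H_{n-2}(\bar F_C;\Z_2)\longrightarrow H_{n-2}(\bar F_C,\partial\bar F_C;\Z_2)$$
is not zero. However, its domain vanishes if $C$ has rank $<n-2$. Otherwise $C$ lies in a peripheral subgroup, and $\bar F_C$ retracts by deformation onto a boundary component. Both cases give a contradiction.
\end{proof}

\begin{prop} \label{compact:prop}
The set $\calD$ is closed in the space of all representations, and its quotient $\calA$ by conjugation is compact.
\end{prop}
\begin{proof}
This is the well-known argument of \cite{Mo, Be, Pa}; for the first assertion see \cite{Wi}. A divergent sequence in $\calA$ yields a non-trivial action of $K$ on a real tree with virtually abelian arc stabilisers. The peripheral subgroups fix points, since they are finitely generated and parabolic throughout the sequence. The action is stable, because ascending chains of virtually abelian subgroups of $K$ terminate. The relative version of Rips' theorem \cite[Theorems 9.5 and 9.6]{BF} then splits the finitely presented group $K$ over a virtually solvable subgroup, keeping the peripheral subgroups elliptic. This contradicts Lemma \ref{split:lemma}.
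\end{proof}

In particular, every continuous function on $\calD$ that is invariant under conjugation is bounded. A constant will be called \emph{uniform} if it does not depend on $\rho\in\calD$.

\subsection{The centres}
Fix a finite generating set $S$ for $K$. For $\rho\in\calD$, the function
$$x\longmapsto\sum_{s\in S}\cosh d(x,\rho(s)x)$$
is convex, analytic, and proper on $\Hy^n$. It thus has a unique minimum point $x(\rho)$, that depends continuously and equivariantly on $\rho$. If we normalise $x(\rho)$ to be the origin, we see that $\calA$ is the quotient of a compact metric space by ${\rm O}(n)$, so it is metrisable.

For $g\in G$, let $c_g$ be the automorphism $k\mapsto gkg^{-1}$ of $K$. The map $g\mapsto c_g$ is injective, because $K$ has trivial centre and $\alpha$ has infinite order in $\Out(K)$. We define
$$\Phi_\rho\colon G\longrightarrow\Hy^n,\qquad \Phi_\rho(g)=x(\rho\circ c_g).$$
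This is a substitute for the orbit map of the action of $G$ that we are looking for. For all $k\in K$ and $g,h\in G$ we have
\begin{equation} \label{cocycle:eqn}
\Phi_\rho(kg)=\rho(k)\Phi_\rho(g),\qquad \Phi_\rho(gh)=\Phi_{\rho\circ c_g}(h).
\end{equation}

\begin{lemma} \label{centres:lemma}
The following hold.
\begin{enumerate}
\item For each $h\in G$, the distance between $\Phi_\rho(g)$ and $\Phi_\rho(gh)$ is bounded independently of $\rho$ and $g$.
\item Each map $\Phi_\rho$ is proper.
\item For each $r$ there is a uniform $\delta>0$ with this property: if $\Gamma$ is a torsion-free discrete group containing $\rho(K)$, its non-trivial elements move every point of the $r$-neighbourhood of $\Phi_\rho(G)$ by at least $\delta$.
\end{enumerate}
\end{lemma}
\begin{proof}
Point (1) follows from (\ref{cocycle:eqn}) and compactness. It implies that the generators $\rho(c_g(s))$, $s\in S$, of $\rho(K)$ move $\Phi_\rho(g)$ by a bounded amount. If $\Phi_\rho(g)$ lies in a given compact set, this leaves finitely many possibilities for $c_g$, whence (2).

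If a point is moved very little by a non-trivial element of $\Gamma$, a very large ball around it lies in a single component of the Margulis region of $\Gamma$. If the point were within $r$ of $\Phi_\rho(g)$, the generators $\rho(c_g(s))$ would preserve that component and $\rho(K)$ would be elementary. This gives (3).
\end{proof}

\subsection{The cusps}
This subsection can be skipped if $F$ is closed. A peripheral subgroup $B$ is a Bieberbach group of rank $n-2$, and it acts via $\rho$ on some horospheres $\R^{n-1}$ preserving a hyperplane. The squares of the elements of its lattice thus act as translations of $\R^{n-1}$. Let $O_B(\rho)$ be the open horoball on whose boundary the shortest of these translations has length $\varepsilon$. It depends continuously on $\rho$.

We fix a uniform $\varepsilon>0$ so small that these horoballs have disjoint closures and avoid $\Phi_\rho(G)$, using the Margulis lemma and Lemma \ref{centres:lemma}. We set
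$$\Omega_\rho=\Hy^n\setminus\bigcup_B O_B(\rho),\qquad N_\rho=\Hy^n/\rho(K),\qquad N^0_\rho=\Omega_\rho/\rho(K).$$
The pair $(N^0_\rho,\partial N^0_\rho)$ is homotopy equivalent to $(\bar F,\partial\bar F)$. Distances are always measured in $\Hy^n$ or in $N_\rho$. Pushing away from the centres of the horoballs gives a retraction $\Hy^n\to\Omega_\rho$ that moves each point by its distance from $\Omega_\rho$. So any subset of $\Omega_\rho$ of bounded diameter can be contracted in $\Omega_\rho$ inside a set of uniformly bounded diameter.

\subsection{The two ends}
Let $t\in G$ generate the factor $\Z$, and let $x_i\in N^0_\rho$ be the image of $\Phi_\rho(t^i)$. By Lemma \ref{centres:lemma} the sequence $x_i$ is proper and has uniformly bounded steps. It therefore tends to an end $E^+$ of $N^0_\rho$ as $i\to+\infty$, and to an end $E^-$ as $i\to-\infty$.

\begin{prop} \label{ends:prop}
The space $N^0_\rho$ has exactly two ends. There is a uniform $L$ such that:
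\begin{enumerate}
\item every proper line in $N^0_\rho$ joining the two ends passes within $L$ of every $x_i$;
\item every point in some neighbourhood of $E^\pm$ lies within $L$ of some $x_i$ with $\pm i\geq 0$;
\item if $E^+\neq E^-$, every point of $N^0_\rho$ lies within $L$ of some $x_i$.
\end{enumerate}
\end{prop}
\begin{proof}
We realise $\alpha$ by a cellular homotopy equivalence of $(\bar F,\partial\bar F)$. Its mapping torus is a finite pair of complexes with fundamental group $G$. We map its universal cover $K$-equivariantly to $(\Omega_\rho,\partial\Omega_\rho)$ as follows. Choose a vertex $v$ in each $G$-orbit and send $gv$ to $\Phi_\rho(g)$. If $gv$ lies in the boundary component associated to $B$, send it instead to the nearest point of $\partial O_B(\rho)$. This point is uniformly close to $\Phi_\rho(g)$ by compactness, since $g^{-1}Bg$ depends only on $v$. Then extend cell by cell, first in the horospheres and then in $\Omega_\rho$, keeping the diameters uniformly bounded.

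We use coefficients in $\Z_2$, and chains relative to $\partial N^0_\rho$. The copies of $\bar F$ in the infinite cyclic cover give cycles $z_i$, each representing the generator of
$$H_{n-1}(N^0_\rho,\partial N^0_\rho)\cong H^1_c(N^0_\rho)\cong\Z_2.$$
We also get chains $w_i$ with $\partial w_i=z_i+z_{i+1}$. Both $z_i$ and $w_i$ lie within a uniform distance $L$ of $x_i$. The locally finite chains
$$w^+=\sum_{i\geq 0}w_i,\qquad w^-=\sum_{i<0}w_i$$
have boundary $z_0$, so the map $H^1_c(N^0_\rho)\to H^1(N^0_\rho)$ is zero. Its kernel is the reduced 0-th cohomology of the space of ends. Hence there are two ends, and every proper line that joins them has odd intersection with every $z_i$. This proves (1).

The degree of $w^+$ is locally constant outside $z_0$, and it takes different values near the two ends. It vanishes near the end that is not $E^+$. So it is 1 near $E^+$, and $w^+$ covers a neighbourhood of $E^+$. The same holds for $w^-$, and we get (2). If $E^+\neq E^-$, the cycle $w^++w^-$ has degree 1 near the ends, hence everywhere, and we get (3).
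\end{proof}

We say that $\rho$ is \emph{folded} if $E^+=E^-$, and \emph{unfolded} otherwise.

\subsection{Convergence to an unfolded representation}
The next lemma plays the role of the covering theorem of Thurston and Canary \cite{Ca}, and of its usual application to strong convergence.

\begin{lemma} \label{strong:lemma}
Let $\rho_j\to\rho$ in $\calD$, with $\rho$ unfolded. There is no sequence of distinct elements $g_j\in G$ such that $\Phi_{\rho_j}(g_j)$ is bounded.
\end{lemma}
\begin{proof}
Suppose that there is one. After passing to a subsequence, the groups $\rho_j(K)$ converge geometrically to a group $\Gamma$ that contains $\rho(K)$. By Lemma \ref{centres:lemma}-(3),
\begin{equation} \label{gap:eqn}
\rho_j(a_j)\to{\rm id}\quad\Longrightarrow\quad a_j=1\ \text{for large } j.
\end{equation}
For the same reason $\Gamma$ is discrete, and by (\ref{gap:eqn}) it is torsion-free.

We first show that $\rho(K)$ has finite index in $\Gamma$. Consider the $\Gamma$-invariant set
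$$Y=\bigcap_{\gamma\in\Gamma}\gamma\,\Omega_\rho.$$
For every $r$, there is a path in $N^0_{\rho_j}$ that starts at $x_0$ and ends when it first reaches distance $r$ from $x_0$. These paths subconverge to a compact connected subset of $\Hy^n/\Gamma$, which contains the image of $x(\rho)$ and a point at distance $r$ from it. This subset lies in $Y/\Gamma$, because each $\gamma O_B(\rho)$ is a limit of horoballs of $\rho_j$. So $Y/\Gamma$ has an unbounded component. Using a maximal 1-separated subset and K\"onig's lemma, we find in $Y/\Gamma$ an infinite 1-separated sequence $y_0,y_1,\ldots$ with steps of length at most 2.

We join consecutive points by shortest geodesics, and lift the resulting path to $N_\rho$ starting from each preimage of $y_0$. We get $[\Gamma:\rho(K)]$ sequences in $N^0_\rho$. By Proposition \ref{ends:prop}-(3) and Lemma \ref{centres:lemma}-(3), there is a $\delta>0$ such that the terms of all these sequences together are $\delta$-separated. Each sequence is proper and has bounded steps, so it tends to $E^+$ or $E^-$. If it tends to $E^+$, by Proposition \ref{ends:prop}-(1) it has a term within $L+3$ of $x_i$ for every sufficiently large $i$. A ball of radius $L+3$ contains a bounded number of $\delta$-separated points. Hence only finitely many sequences tend to $E^+$, and likewise to $E^-$. The index is finite.

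We now show that $\Gamma=\rho(K)$. Let $\gamma=\lim\rho_j(a_j)$ be a loxodromic element of $\Gamma$. We have $\gamma^q=\rho(a)$ for some $q\geq 1$ and $a\in K$, so $a_j^q=a$ for large $j$ by (\ref{gap:eqn}). Since $\rho(a)$ is loxodromic, the centraliser of $a$ is infinite cyclic and $a$ has at most one $q$-th root. So $a_j$ is eventually constant and $\gamma\in\rho(K)$. This suffices, because a non-elementary group is generated by its loxodromic elements.

Finally, for each $s\in S$ the isometries $\rho_j(c_{g_j}(s))$ are bounded. They subconverge to an element of $\Gamma=\rho(K)$, so by (\ref{gap:eqn}) the sequence $c_{g_j}(s)$ is constant along a subsequence. Therefore infinitely many $g_j$ coincide, a contradiction.
\end{proof}

\subsection{No representation is folded}
We now let $\alpha$ act on the compact space $\calA$.

\begin{prop} \label{proper:prop}
Every $\rho\in\calD$ is unfolded. For every $r$ there is a finite set $G_r\subset G$ such that, for all $\rho\in\calD$ and $g,h\in G$,
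$$d\big(\Phi_\rho(g),\Phi_\rho(gh)\big)\leq r\quad\Longrightarrow\quad h\in G_r.$$
\end{prop}
\begin{proof}
Let $T$ be the homeomorphism $[\rho]\mapsto[\rho\circ c_t]$ of $\calA$. It leaves $N_\rho$ unchanged and shifts the sequence $x_i$ by one. The function
$$m(\rho)=\max\big\{|j|\ :\ d(x_0,x_j)\leq L\big\}$$
is finite and Borel on $\calA$. If $\rho$ is folded, for all large $i$ the point $x_i$ lies deep in $E^-$, and hence within $L$ of some $x_j$ with $j\leq 0$. So
\begin{equation} \label{fold:eqn}
\rho\ \text{is folded}\quad\Longrightarrow\quad m(T^i\rho)\geq i\ \text{for all large } i.
\end{equation}

Suppose that some $\rho$ is folded. The accumulation points of its forward orbit form a non-empty compact invariant set, which supports an invariant probability measure. By Poincar\'e recurrence, almost every $\sigma$ in this set has $m(T^i\sigma)=m(\sigma)$ for infinitely many $i>0$. Such a $\sigma$ is unfolded by (\ref{fold:eqn}). It is the limit of a sequence $T^{i_j}\rho$ with $i_j\to\infty$, along which $m$ tends to infinity. This contradicts Lemma \ref{strong:lemma}.

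For the second assertion we may suppose that $g=1$ by (\ref{cocycle:eqn}). It then follows from Lemma \ref{strong:lemma} and the compactness of $\calA$.
\end{proof}

\subsection{The quasi-isometry}
We can now compare any two representations.

\begin{prop} \label{qi:prop}
For every $\rho,\rho'\in\calD$ there is a quasi-isometry $q$ of $\Hy^n$ with $q\circ\rho(k)=\rho'(k)\circ q$ for all $k\in K$.
\end{prop}
\begin{proof}
Every $y\in\Omega_\rho$ lies within $L$ of some $\Phi_\rho(g)$. We choose $g$ in a $K$-equivariant way and set $q(y)=\Phi_{\rho'}(g)$. By Proposition \ref{proper:prop} and Lemma \ref{centres:lemma}-(1), the map $q\colon\Omega_\rho\to\Omega_{\rho'}$ sends pairs at bounded distance to pairs at bounded distance. The map obtained by exchanging $\rho$ and $\rho'$ is a coarse inverse. If $F$ is closed we are done.

If $y\in\partial O_B(\rho)$, some non-trivial $b\in B$ moves $\Phi_\rho(g)$ by at most $2L+\varepsilon$, so $g^{-1}bg\in G_{2L+\varepsilon}$. Distinct peripheral subgroups intersect trivially, hence there are finitely many possibilities for $g^{-1}Bg$. By compactness $q(y)$ is at bounded distance from $\partial O_B(\rho')$. After a bounded modification, $q$ sends $\partial O_B(\rho)$ to $\partial O_B(\rho')$, and it is coarsely Lipschitz for the Euclidean metrics, with constants independent of $B$.

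As in \cite{Sch}, we extend $q$ by sending the ray from $y$ to the centre of $O_B(\rho)$ isometrically to the ray from $q(y)$ to the centre of $O_B(\rho')$. Horospherical distances contract at the same rate on both sides, so the extension is coarsely Lipschitz. The same holds for its coarse inverse.
\end{proof}

The last step is the zooming argument of Tukia \cite{Tu}, in the form used by McMullen \cite{McM}.

\begin{prop} \label{point:prop}
Any two representations $\rho,\rho'\in\calD$ are conjugate.
\end{prop}
\begin{proof}
The quasi-isometry $q$ extends to a quasiconformal homeomorphism $\psi$ of $S^{n-1}$ that conjugates $\rho$ to $\rho'$. Such a map has an invertible differential almost everywhere, and it is a M\"obius transformation if the differential is almost everywhere a similarity. Let $\zeta$ be a point where the differential $A$ exists and is invertible, and which is not the centre of any of the horoballs $O_B(\rho)$. We use the upper half-space model with $\zeta=\psi(\zeta)=0$.

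The vertical ray that ends at $0$ contains points of $\Omega_\rho$ at heights $s_j\to 0$, and each is within $L$ of some $\Phi_\rho(g_j)$. Let $D_j$ be the dilation by $1/s_j$. The representations $D_j(\rho\circ c_{g_j})D_j^{-1}$ have bounded centres, so they subconverge to some $\sigma\in\calD$. The maps $D_j\psi D_j^{-1}$ converge to $A$. It follows that $A\sigma(k)A^{-1}$ is a M\"obius transformation for all $k\in K$.

Some $\sigma(k)$ does not fix $\infty$, and hence sends some affine hyperplane to a round sphere in $\R^{n-1}$. The image of this sphere under $A$ is again round, so $A$ is a similarity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{extension:teo}]
Let $\rho\in\calD$. For every $g\in G$, Proposition \ref{point:prop} provides an isometry $\iota(g)$ that conjugates $\rho$ to $\rho\circ c_g$. It preserves $\Omega_\rho$ and the limit set of $\rho(K)$, and it sends $x(\rho)$ to $\Phi_\rho(g)$. So $\Omega_\rho$ lies at bounded distance from the convex hull of the limit set, which must be the whole sphere. The centraliser of $\rho(K)$ is thus trivial. Hence $\iota(g)$ is unique, and $\iota$ is an injective homomorphism that extends $\rho$. Its orbit map $\Phi_\rho$ is proper and has $L$-dense image in $\Omega_\rho$. So $\iota(G)$ is discrete and acts cocompactly on $\Omega_\rho$, and therefore it is a lattice.
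\end{proof}

\begin{proof}[Proofs of Theorem \ref{main:teo} and Corollary \ref{cyclic:cor}]
Suppose that the three conditions hold. The group $G$ of the mapping torus is torsion-free, so $\Omega_\rho/\iota(G)$ is a truncated finite-volume hyperbolic manifold. Both this manifold and the mapping torus are aspherical with aspherical boundary, and their peripheral subgroups are the normalisers in $G$ of the peripheral subgroups of $K$. They are hence homotopy equivalent as pairs.

Conversely, a non-trivial normal subgroup $K$ of a lattice is non-elementary and has trivial centraliser, so the quotient injects in $\Out(K)$. Each of its virtually abelian subgroups of rank $\geq 2$ fixes a unique parabolic point. This gives the three conditions. It also gives one implication in Corollary \ref{cyclic:cor}, and the other is Theorem \ref{extension:teo}.
\end{proof}

\section{The necklace} \label{necklace:section}

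We turn to Theorem \ref{product:teo}. We use chains of round balls, as in \cite{GLT}, and the bending construction \cite{JM}. We write $F_0=\Hy^{n-1}/\Lambda_0$, and we may suppose that $F_0$ is orientable. A hyperplane of $\Hy^{n-1}$ is \emph{rational} if its stabiliser in $\Lambda_0$ acts cocompactly on it. We need only two consequences of arithmeticity: rational hyperplanes are dense among all hyperplanes, and convex cocompact subgroups of $\Lambda_0$ are separable \cite{BHW}.

\subsection{Necklaces}
Write $M=\Hy^3/\Delta$ and let $\Delta$ act on $\Hy^n\supset\Hy^3$, trivially in the normal directions. We set
$$Q=\Hy^n/\Delta,\qquad \bar Q=\big(\overline{\Hy}{}^n\setminus\partial\Hy^3\big)/\Delta\cong M\times D^{n-3}.$$
Half-spaces are closed subsets of $\overline{\Hy}{}^n$. Two of them \emph{cross} if their boundary hyperplanes meet transversely in $\Hy^n$.

\begin{defn}
A \emph{necklace} is a $\Delta$-equivariant family of half-spaces disjoint from $\partial\Hy^3$, indexed by the vertices of a tree on which $\Delta$ acts freely and cocompactly. We require that adjacent half-spaces cross, and that distinct non-adjacent ones are disjoint.
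\end{defn}

The frontier of the union of the half-spaces projects to a closed subset $X\subset Q$. This is a piecewise geodesic hypersurface, bent along finitely many disjoint \emph{walls}, always towards the same side. Each of its faces is a finite-sided polyhedron, whose sides have disjoint closures. Intrinsically $X$ is a complete hyperbolic manifold $\Hy^{n-1}/P$, where $P\cong\Delta$ is a Schottky group.

The closure $\bar X$ of $X$ in $\bar Q$ is a compact hypersurface with corners. We can smooth it by a small perturbation, and the result $\bar X'$ is unique up to isotopy. The necklace is \emph{unknotted} if both sides of $X'=\bar X'\cap Q$ in $Q$ are diffeomorphic to $X'\times[0,\infty)$. This property is preserved when the necklace is moved continuously through necklaces.

\subsection{Flexible chains}
A \emph{chain} is a sequence $H_0,\ldots,H_l$ of half-spaces in which consecutive ones cross. Let $W_j$ be the intersection of the hyperplanes that bound $H_{j-1}$ and $H_j$. Let $r_j$ be the rotation around $W_j$, of angle $\theta_j\in(0,\pi)$, that sends $H_{j-1}$ to $H_j$. The \emph{transport} of the chain is $\tau=r_l\cdots r_1$, and its \emph{unfolded walls} are the hyperplanes
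$$A_j=(r_{j-1}\cdots r_1)^{-1}W_j$$
of $\partial H_0$. We have
$$\tau=r(A_1,\theta_1)\cdots r(A_l,\theta_l),$$
where $r(A,\theta)$ is the rotation of angle $\theta$ around a suitably cooriented $A$. Conversely, any cooriented hyperplanes $A_j$ and angles $\theta_j$ determine a chain that starts at $H_0$. A chain is \emph{flexible} if the infinitesimal rotations around the $W_j$ span $\mathfrak{so}(n,1)$.

\begin{lemma} \label{flexible:lemma}
A chain with $l>n(n+1)$ becomes flexible after an arbitrarily small perturbation of $H_1,\ldots,H_{l-1}$. Given a flexible chain, every sufficiently small perturbation of $A_1,\ldots,A_l$ and $\tau$ is realised by a nearby chain starting at $H_0$.
\end{lemma}
\begin{proof}
In $\mathfrak{so}(n,1)=\Lambda^2\R^{n,1}$, the rotation around $W_j$ is a multiple of $u_{j-1}\wedge u_j$, where $u_j$ is the unit normal of $H_j$. When $(u,u')$ varies in an open set of pairs of unit vectors, the products $u\wedge u'$ span the whole space. So we obtain a basis by perturbing $n(n+1)/2$ disjoint pairs, one at a time.

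The derivative of $\tau$ with respect to $\theta_j$, multiplied on the right by $\tau^{-1}$, is the infinitesimal rotation around $W_j$. On a flexible chain $\tau$ is thus a submersion as a function of the angles, and the implicit function theorem applies.
\end{proof}

\subsection{An arithmetic necklace}
We use the mixing property to move $P$ inside $\Lambda_0$. Perturbing a free group into a lattice is an idea that appears in \cite{Bo}.

\begin{prop} \label{necklace:prop}
There is an unknotted necklace such that $P<\Lambda_0$ and the walls of $X$ lift to rational hyperplanes.
\end{prop}
\begin{proof}
By the tameness theorem \cite{Ag, CG}, the manifold $M$ is an open handlebody. Pick a bouquet of circles that is a spine of $M$, and place it in $M\times\{e\}\subset\partial\bar Q$. Its loops give a basis $\gamma_1,\ldots,\gamma_k$ of $\Delta$. We use the upper half-space model with $\infty\in\partial\Hy^3$, where the half-spaces that we need are Euclidean half-balls.

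Let $H$ be a small half-ball centred at a lift of the vertex. After an isotopy, the bouquet is radial in $H$, and the rest of its $i$-th loop lifts to a polygonal arc from $H$ to $\gamma_iH$, with at least three segments and orthogonal to both half-balls. We centre a small half-ball at each corner of these arcs. Along each remaining segment we put a \emph{string} of equal half-balls, centred at equally spaced points that include the two endpoints, with radius $2/3$ of the spacing. If all the strings are fine enough, the translates of these half-balls form a necklace.

This necklace is unknotted. Each string is a solid of revolution around its segment. So the union of the half-balls in $\bar Q$ consists of 0-handles, joined by 1-handles whose cores are the segments, and it is a regular neighbourhood of the bouquet. After removing a closed subset of its boundary, $\bar Q$ becomes $Y\times[0,\infty)$ with $Y=M\times\R^{n-4}$. The regular neighbourhood is isotopic to $Y_0\times[0,1]$, where $Y_0$ is compact and $Y\setminus\inte Y_0\cong\partial Y_0\times[0,\infty)$. By sliding along this collar we get a diffeomorphism of $Q=Y\times(0,\infty)$ that sends the smoothed frontier to $Y\times\{1\}$. All the modifications made below preserve unknottedness.

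We identify $\partial H$ with $\Hy^{n-1}$, and the orientation-preserving stabiliser $J$ of $H$ with $\Isom^+(\Hy^{n-1})$. Let $\tau_i$ be the transport of the chain from $H$ to $\gamma_iH$. By unfolding the faces along this chain we see that $P$ is generated by the elements
$$a_i=\tau_i^{-1}\gamma_i\in J.$$

We make the first and the last string of each chain flexible. By Lemma \ref{flexible:lemma} there is a neighbourhood $O$ of the identity in $J$ such that, for any $u,v\in O$, we can multiply the transport of the first string on the right by $u$, and that of the last on the left by $\gamma_iv\gamma_i^{-1}$. Here the two half-balls that a string connects are included in its chain, and they do not move. The operation replaces $a_i$ with $u^{-1}a_iv^{-1}$.

The neighbourhood $O$ is unaffected if we make the intermediate strings finer. When we do so $a_i$ tends to infinity in $J$, because consecutive walls in a string are at a fixed positive distance. The action of $J$ on $\Lambda_0\backslash J$ is mixing \cite{HM}, so eventually $O^{-1}a_iO^{-1}$ intersects $\Lambda_0$. We can thus arrange that $a_i\in\Lambda_0$ for all $i$.

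Finally, each of the chains from $H$ to $\gamma_iH$ is still flexible. We use Lemma \ref{flexible:lemma} once more to make its unfolded walls rational, without changing its transport.
\end{proof}

\section{The product manifolds} \label{product:section}

We fix the necklace of Proposition \ref{necklace:prop}. We now remove from $Q$ a thin product region that lies over the ends of $X$. In its place we glue a product region that lies over the remaining part of a closed manifold $F$.

\subsection{The bent hyperplane}
Let $Y_\theta\subset\Hy^n$ be the frontier of the union of two half-spaces that cross along $W$ with angle $\theta$. It is intrinsically isometric to $\Hy^{n-1}$. The planes orthogonal to $W$ foliate $\Hy^n$, and each meets $Y_\theta$ in two rays with a common origin. If $D$ is large, the geodesics orthogonal to the rays at distance $D$ from the origin cut off two half-planes with disjoint closures, each meeting only one ray. We fix a $D$ that works for all the angles of $X$ and for all $\theta\leq\pi/2$, and we set $R=3D+1$.

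On one of these planes we choose a complete smooth vector field with the following properties. It is invariant under the reflection that exchanges the rays. Each orbit crosses their union exactly once, transversely, leaving the half-spaces. On the two half-planes, it is the unit field tangent to the geodesics orthogonal to the ray. We spread this field over $\Hy^n$ using the isometries of $W$. Its flow is a homeomorphism
$$\Psi_\theta\colon Y_\theta\times\R\longrightarrow\Hy^n.$$
We also allow $\theta=0$, in which case there is no wall and $\Psi_0$ is the normal exponential map of a hyperplane. We have:
\begin{enumerate}
\item[(a)] the line $\Psi_\theta(y\times\R)$ lies in the plane through $y$ orthogonal to $W$, and it is the normal geodesic to $Y_\theta$ if $d(y,W)\geq D$;
\item[(b)] if $\Psi_\theta(y,s)$ and $\Psi_\theta(y',s')$ are at distance $\leq 1$, then $d(y,y')\leq 2D+1$ in $Y_\theta$;
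\item[(c)] if $\zeta$ is a point at infinity of $Y_\theta$, then $\Psi_\theta(y,s)\to\zeta$ if and only if $y\to\zeta$.
\end{enumerate}
Property (b) follows from (a), since the orthogonal projections to $W$ and to the two hyperplanes are 1-Lipschitz. To get (c), note that when $y\to\zeta$ the line lies in a geodesic subspace through $y$ that leaves every compact set. On the other hand, the lines over a compact set do not accumulate at any point at infinity of $Y_\theta$.

Let now $Y$ be any complete hyperbolic $(n-1)$-manifold, with finitely many disjoint properly embedded geodesic walls labelled by angles. A point of $Y$ is \emph{free} if the closed ball of radius $R$ around one of its lifts meets at most one lifted wall. If $Y^\circ$ is an open set of free points, the maps $\Psi_\theta$ are the charts of a hyperbolic structure on $Y^\circ\times\R$. They are compatible by (a) and by symmetry, and the factor $\R$ defines a smooth vector field $\xi$. Note that a single $\Psi_\theta$ describes the structure over the whole ball of radius $2D+1$ around a lift of a free point.

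\subsection{The outer region of $Q$}
Only finitely many pairs of lifted walls of $X$, up to the action of $P$, are within $2R$ of each other, and these pairs have disjoint closures. So the set $X^\circ$ of free points of $X$ has compact complement. The models $\Psi_\theta$ define a local isometry $\Psi\colon X^\circ\times\R\to Q$ that extends the inclusion.

\begin{lemma} \label{outer:lemma}
There is a compact set $Z_0\subset X$ such that $\Psi$ is defined and injective over a neighbourhood of the closure of $X\setminus Z_0$, it is proper over this closure, and the corresponding lines meet $X$ only once. The image of $(X\setminus Z_0)\times\R$ contains the intersection of $Q$ with a neighbourhood of $\partial\bar X$.
\end{lemma}
\begin{proof}
Each point $\zeta$ of the compact set $\partial\bar X$ lies in the closure of at most one wall. So near $\zeta$ the hypersurface $X$ and the map $\Psi$ coincide with some $Y_\theta$ and $\Psi_\theta$. By (c), the whole line over $y$ tends to $\zeta$ when $y$ does, and the lines over the points near $\zeta$ fill a neighbourhood of $\zeta$. This gives the properness and the last assertion, and it shows that far lines avoid any given compact set.

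If injectivity failed outside every compact set, we would find pairs of distinct points with the same image whose projections to $X$ converge to the same $\zeta$. This is impossible because $\Psi_\theta$ is injective. Finally, a far line avoids a large compact part of $X$, and by injectivity it meets the rest only once.
\end{proof}

We extend $\xi$ from $\Psi((X\setminus Z_0)\times\R)$ to a vector field on $Q$ transverse to $X$. Let $U$ be the union of $\Psi((X\setminus Z_0)\times\R)$ and of the orbits of $Z_0$ for a short open interval of time. It is an open set in which every orbit crosses $X$ exactly once.

By Lemma \ref{outer:lemma}, the set $U$ contains the intersection of $Q$ with a neighbourhood of $\bar X$, that we take to be disjoint from $M$. Inside this neighbourhood we push a smoothing of $\bar X$ slightly to each side of $\bar X$. Let $E\subset Q$ be the closed set obtained by removing the open region between these two hypersurfaces. We have $M\subset E$, and $U$ contains both $\partial E$ and $Q\setminus E$. Since the necklace is unknotted, we have $E\cong\partial E\times[0,\infty)$. By pushing along this product we get:
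\begin{enumerate}
\item[$(*)$] every compact subset of $E$ is sent into $U$ by some diffeomorphism of $Q$ with compact support in $\inte E$.
\end{enumerate}

We now fix a compact set $Z\subset X$ with connected interior, which carries $\pi_1(X)$ and contains the $(4D+3)$-neighbourhood of $Z_0$. We take it so large that the lines over $X\setminus\inte Z$ avoid $E$.

\subsection{The closed manifold $F$}
Let $\tilde Z\subset\Hy^{n-1}$ be the preimage of $Z$. To get a deformation parameter, we add one \emph{extra wall} to the abstract manifold $X$. This is a rational hyperplane that cuts off a tiny half-space from a face, near a point at infinity that is not in the closure of any wall. We choose it so that its $R$-neighbourhood misses $\tilde Z$ and the $R$-neighbourhoods of the other walls, and we label it with an arbitrary angle $\theta_0\in(0,\pi/2]$.

Let $\calW$ be the $P$-invariant family of all the lifted walls, including the extra ones. No point outside $\tilde Z$ is within $R$ of two of them. The following use of separability is similar to that in \cite{Ag2}.

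\begin{lemma} \label{closing:lemma}
There is a finite-index subgroup $\Lambda<\Lambda_0$ containing $P$ such that:
\begin{enumerate}
\item $Z$ embeds in $F=\Hy^{n-1}/\Lambda$;
\item two walls of $\calW$ are $\Lambda$-equivalent only if they are $P$-equivalent;
\item a wall of $\Lambda\calW$ that is within $R$ of $\tilde Z$ belongs to $\calW$;
\item no point outside $\Lambda\tilde Z$ is within $R$ of two walls of $\Lambda\calW$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $W^R$ be the closed $R$-neighbourhood of $W\in\calW$. The two regions adjacent to $W$ have finitely many sides and meet $\tilde Z$ in a bounded set. We can therefore choose $P$-equivariantly some pairwise disjoint compact neighbourhoods $U_W\subset\overline{\Hy}{}^{n-1}$ of the spheres at infinity of the walls, so that $U_W$ misses the closure of $\tilde Z$ and $V^R$ for every other $V\in\calW$.

All but finitely many elements of the stabiliser of $W$ in $\Lambda_0$ send the complement of $U_W$ into the interior of $U_W$. By residual finiteness, this holds for all the non-trivial elements of a finite-index subgroup $C_W$, that we choose $P$-equivariantly. Let $\Lambda'$ be generated by $P$ and the groups $C_W$. It is convex cocompact by the Klein combination theorem (see \cite{DK}), applied to $P$ and to one $C_W$ for each orbit of walls.

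We check that $\Lambda'$ has the four properties. Each of its elements has the form $c_1\cdots c_m\,p$, with $p\in P$, non-trivial $c_i\in C_{W_i}$, and $W_i\neq W_{i+1}$. If $m\geq 1$, the product $c_1\cdots c_m$ sends both $\tilde Z$ and $V^R$, for every $V\in\calW$ other than $W_m$, into $U_{W_1}$. This gives (1).

Since $c_m$ preserves $W_m$, every translate of a wall $W\in\calW$ can be written as $c_1\cdots c_mV$ with $V\in PW$, and either $m=0$ or $V\neq W_m$. If $m\geq 1$, its $R$-neighbourhood misses $\tilde Z$ and the $R$-neighbourhoods of all the walls of $\calW$ except $W_1$. By applying $c_1^{-1}$ we see that it is not $W_1$, and that its $R$-neighbourhood can meet $W_1^R$ only if $m=1$, and only inside $c_1\tilde Z$. This gives (2), (3), and (4).

The group $\Lambda'$ acts cocompactly on the union $Y$ of all the translates of $\tilde Z$ and of the sets $W^R$. Since it is separable, it lies in a finite-index subgroup $\Lambda$ such that $\lambda Y\cap Y=\emptyset$ for all $\lambda\in\Lambda\setminus\Lambda'$. The four properties pass to $\Lambda$.
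\end{proof}

The closed manifold $F$ contains $Z$ and finitely many disjoint closed walls labelled by angles. The walls that come within $R$ of $Z$ are the same as in $X$, and every point of $F\setminus Z_0$ is free.

\subsection{The manifold $N$}
We consider the hyperbolic manifolds
$$N_1=Q\setminus\Psi\big((X\setminus\inte Z)\times\R\big),\qquad N_2=(F\setminus Z_0)\times\R,$$
and we glue them via $\Psi$ along $(\inte Z\setminus Z_0)\times\R$. The result $N$ is Hausdorff, because $\Psi(\partial Z\times\R)$ is disjoint from $N_1$. It contains $E$, and hence $M$, as a closed subset. It also contains a bent copy of $F$.

\begin{prop} \label{complete:prop}
The manifold $N$ is complete. If $M$ has no cusps, neither does $N$.
\end{prop}
\begin{proof}
We call a point $(y,s)\in N_2$ \emph{outer} if $d(y,Z_0)>2D+1$. By (b), the exponential map at an outer point is defined on the unit ball. Any other point of $N$ lies in $N_1$. The unit ball around it in $Q$ is contained in $N_1$, again by (b) and by the choice of $Z$. So every geodesic can be prolonged by a unit length, and $N$ is complete.

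Consider a geodesic loop of length $\leq 1$ based at an outer point. It lifts to a segment from $\Psi_\theta(y,s)$ to $\Psi_\theta(\lambda y,s)$, where $y\in\Hy^{n-1}$ is free, $\lambda\in\Lambda$ is non-trivial, and $d(y,\lambda y)\leq 2D+1$. Suppose that some wall $W$ separates $y$ from $\lambda y$, or is within $D$ of one of them. Then $W$ is within $R$ of both, so $\lambda W=W$ by freeness. By projecting the segment to $W$ and using (a), we find that its length is at least the systole of $F$. If there is no such wall, we reach the same conclusion by projecting to the hyperplane that contains $y$ and $\lambda y$.

All the sufficiently short geodesic loops of $N$ are thus geodesic loops in $N_1\subset Q$. A cusp of $N$ would give a continuous family of such loops with length tending to zero, and hence a parabolic element in $\Delta$.
\end{proof}

\begin{prop} \label{diffeo:prop}
The manifold $N$ is diffeomorphic to $F\times\R$.
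\end{prop}
\begin{proof}
In the open set $U_N=(U\cap N_1)\cup N_2$ every orbit of $\xi$ crosses the bent copy of $F$ exactly once. We round its corners slightly, and get a smooth hypersurface $F'\cong F$ that is disjoint from $E$ and still crosses every orbit once, transversely. So $U_N\cong F'\times\R$ is a tubular neighbourhood of $F'$.

Let $C\subset N$ be compact. By $(*)$ there is a diffeomorphism $h$ of $N$, supported in $E$, that sends $C\cap E$ into $U_N$. Since $N\setminus E\subset U_N$, we have $h(C)\subset U_N$. Therefore $h^{-1}(U_N)$ is a tubular neighbourhood of $F'$ that contains $C$.

It follows that $N$ is an increasing union of closed tubular neighbourhoods $F'\times[-1,1]$ of $F'$, each lying in the interior of the next. By the uniqueness of tubular neighbourhoods, each is obtained from the previous one by adding two collars. Hence $N\cong F'\times\R$.
\end{proof}

\subsection{The deformation}
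The manifolds $F$ and $N_1$ do not depend on the angle $\theta_0$ of the extra wall. The holonomy of $N$ is obtained by bending $\Lambda$ along the walls, so it varies continuously with $\theta_0\in(0,\pi/2]$. Consider the two faces adjacent to a lift of the extra wall. The stabiliser of each acts cocompactly on it, so its limit set spans the hyperplane that contains the face. The angle between these two hyperplanes is $\theta_0$, which is therefore determined by the conjugacy class of the holonomy. This concludes the proof of Theorem \ref{product:teo}.

\section{Further research} \label{further:section}

The hyperbolic manifolds $F\times\R$ met in this paper are of two very different kinds. The cyclic covers have bounded cross-sections, and their limit set is the whole sphere. Those of Corollary \ref{wild:cor} degenerate along a 3-dimensional submanifold and contain half-spaces. We do not know if there is anything in between.

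\begin{quest}
Let $F$ be closed, of dimension $\geq 3$. If the limit set of a hyperbolic manifold $F\times\R$ is the whole sphere, must it cover a closed manifold?
\end{quest}

Every degenerate surface group in dimension three is a limit of quasi-Fuchsian ones. Our examples are obtained by bending, but we have no control on what happens when the angles are decreased to zero.

\begin{quest}
Can the holonomies in Corollary \ref{wild:cor} be chosen in the closure of the set of convex cocompact deformations of the Fuchsian representation?
\end{quest}

Theorem \ref{main:teo} moves the search for fibering hyperbolic manifolds from the total space to the fiber. It is enough to find a discrete faithful representation of the fiber group, with no requirement on the volume or on the compatibility with the monodromy.

\begin{quest}
For which odd $n$ is there an atoroidal $(n-1)$-manifold whose fundamental group has an outer automorphism of infinite order, and embeds discretely in $\Isom(\Hy^n)$?
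\end{quest}

\end{document}
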